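\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\arabic*)}}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\Rob}{\mathscr{R}}
\newcommand{\W}{\mathscr{W}}
\newcommand{\EC}{\mathscr{E}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\irr}{\mathrm{irr}}
\newcommand{\Iw}{\mathrm{Iw}}
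\newcommand{\rig}{\mathrm{rig}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Symb}{Symb}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ad}{ad}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title[Central derivatives in Coleman families]{Central derivatives in Coleman families and applications to $p$-adic heights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every Coleman family of positive slope and trivial tame character, we prove that the two-variable $p$-adic $L$-function vanishes along the central line to order exactly $0$ or $1$, according to the sign. This is the positive-slope case of Greenberg's conjecture on generic orders of vanishing. As an application, all but finitely many classical members of trivial character satisfy the rank part of the $p$-adic Birch and Swinnerton-Dyer conjecture and Schneider's conjecture on the non-degeneracy of the $p$-adic height. Nothing is assumed about the residual representation or about the rank of any member.
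\medskip

\noindent\textsc{R\'esum\'e.} Pour toute famille de Coleman de pente strictement positive et de caract\`ere mod\'er\'e trivial, nous montrons que la fonction $L$ $p$-adique \`a deux variables s'annule le long de la droite centrale \`a l'ordre exactement $0$ ou $1$, selon le signe. Nous en d\'eduisons, pour presque tous les membres classiques de caract\`ere trivial, l'\'egalit\'e des rangs pr\'edite par la conjecture de Birch et Swinnerton-Dyer $p$-adique et la non-d\'eg\'en\'erescence de la hauteur $p$-adique.
\end{abstract}

\maketitle

\section{Introduction}
In this article $p$ is an odd prime and $N\geq 1$ is an integer not divisible by $p$.

Iwasawa-theoretic invariants tend to be constant in a $p$-adic family of modular forms, away from finitely many members. For Coleman families, Nuccio, Ochiai and Ray \cite{NOR} proved this for the $\lambda$-invariant of the fine Selmer group, assuming that $\mu=0$ and that the residual representation is irreducible at $p$. Results of this kind compare the members with one another, and leave open what the generic behaviour is. At the centre of the functional equation there is a precise prediction, made by Greenberg for Hida families (see \cite{Gre} and \cite{How}): the generic order of vanishing, complex or $p$-adic, should be the smallest one that the sign allows. Our aim is to prove the $p$-adic prediction for all Coleman families of positive slope.

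We fix a Coleman family $\sum a_mq^m$ of tame level $N$ and trivial tame character, new at $N$ (see \cite{Cole} or \cite[Theorem~3.2]{NOR}). The $a_m$ are analytic functions on a closed disc of weights centred at an even integer $k_0$, and the slope $h=v_p(a_p)$ is constant. Let $Z$ be the set of integers $k>2h+2$ in this disc with $k\equiv k_0\pmod{p-1}$. For $k\in Z$, the member $f_k$ is a $p$-stabilization of a newform $g_k\in S_k(\Gamma_0(N))$. Put $r_k=0$ if the root number of $g_k$ is $+1$, and $r_k=1$ if it is $-1$. If $\mu_{f_k}$ is the distribution of \cite{MTT}, the branch of the $p$-adic $L$-function through the central point is
\[
L_p(f_k,s)=\int_{\Z_p^\times}z^{k/2-1}\langle z\rangle^{s-k/2}\,d\mu_{f_k}(z).
\]

\begin{introtheorem}[see Theorem \ref{thm:order}]\label{thm:A}
Assume that $h>0$. Then $\ord_{s=k/2}L_p(f_k,s)=r_k$ for all but finitely many $k\in Z$.
\end{introtheorem}

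Thus, for each of the two classes of $k$ modulo $2(p-1)$, the two-variable $p$-adic $L$-function vanishes along $s=k/2$ to order exactly $0$ or $1$.

The main case is that of root number $-1$, where the derivative is essentially a cyclotomic $p$-adic height. Schneider \cite{Sch} conjectured that such heights are non-degenerate, and this is unknown even in rank one. Let $V_k$ be the self-dual twist of the Galois representation of $g_k$. The Frobenius eigenline of eigenvalue $a_p(k)p^{-k/2}$ splits the Hodge filtration of $D_{\mathrm{cris}}(V_k)$, and so defines a cyclotomic $p$-adic height pairing on the Bloch--Kato Selmer group $H^1_f(\Q,V_k)$ (see \cite{Nek} and \cite{Ben}).

\begin{introtheorem}[see Theorem \ref{thm:height}]\label{thm:B}
Assume that $h>0$. For all but finitely many $k\in Z$:
\begin{enumerate}
\item $\dim H^1_f(\Q,V_k)=\ord_{s=k/2}L_p(f_k,s)=r_k$;
\item the $p$-adic height pairing on $H^1_f(\Q,V_k)$ is non-degenerate;
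\item the characteristic ideal of the dual fine Selmer group of $V_k$ over the cyclotomic $\Z_p$-extension of $\Q$ does not vanish at the trivial character.
\end{enumerate}
\end{introtheorem}

Earlier work on the non-vanishing of $p$-adic heights uses a special feature of the form. In the presence of complex multiplication there are the theorems of Bertrand \cite{Bert}, of Rubin \cite[Appendix]{AH} and of Burungale--Disegni \cite{BD}. For elliptic curves of rank one, Kobayashi \cite{Kob} treated supersingular primes, where the two $p$-stabilizations are conjugate. At ordinary primes, B\"uy\"ukboduk--Pollack--Sasaki \cite{BPS} showed that one of the two stabilizations has non-trivial height, without saying which. Other authors propagate minimal rank from one member of a family to the others (see \cite{How}, \cite{PPV} and \cite{Vig}), and they need such a member to start from. Our theorems apply equally to a family passing through an elliptic curve of rank three.

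The proof leaves the given disc. The irreducible component $C$ of the eigencurve containing the family has non-classical points $y=\theta^{k-1}y'$, where $y'$ has weight $2-k$. At such a point, the $p$-adic $L$-function is that of $y'$ multiplied by an explicit factor with a simple central zero. This factorization goes back to Bella\"iche \cite{Bel}. The signs of $y$ and $y'$ are opposite, so a central \emph{derivative} at $y$ is a central \emph{value} at $y'$. We show that all these central values are governed by one section $\xi$ of a line bundle on the spectrum of the big Hecke algebra, that $\xi$ is generically non-zero, and that the points $y$ are Zariski-dense in a component of this spectrum. Hence the derivative is non-zero at some point of $C$, and analytic continuation brings us back to the given disc.

The section $\xi$ is the modular symbol $\{\infty\}-\{0\}$, viewed as a functional on completed cohomology as in the work of Emerton \cite{Eme}, Zhou \cite{Zho} and Colmez--Wang \cite{CW}. The line bundle is an automorphic form of the local sign decomposition of Burungale--Kobayashi--Nakamura--Ota \cite{BKNO}. We construct it directly, because we need it at all primes and for all residual representations. The non-vanishing of $\xi$ is proved by removing the primes of the level one at a time, a strategy borrowed from Khare--Wintenberger \cite{KW} and Newton--Thorne \cite{NT2}. The density of the points $y$ rests on a theorem of Hattori--Newton \cite{HN} and on the halo theorem of Liu--Wan--Xiao \cite{LWX}, in the generality of the preprint of Diao--Yao \cite{DY}. Ordinary components have no such points, and we prove nothing about Hida families. Nor do we treat the derivative of the complex $L$-function.

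The article is organized as follows. Section~\ref{sec:prelim} contains a counting lemma and recalls what we need of the $p$-adic Langlands correspondence. Section~\ref{sec:symbols} introduces the big Hecke algebra. The section $\xi$ is constructed in Section~\ref{sec:periods} and shown to be non-zero in Section~\ref{sec:switch}. Section~\ref{sec:theta} studies the points $y$. Theorems~\ref{thm:A} and~\ref{thm:B} are proved in Section~\ref{sec:main}, and Section~\ref{sec:examples} gives examples.

\section{Preliminaries on Iwasawa algebras and Banach representations}\label{sec:prelim}
In Sections~\ref{sec:prelim}--\ref{sec:switch}, $\ell$ is an arbitrary prime, possibly $2$. Let $E$ be a finite extension of $\Q_\ell$, which we enlarge when needed, with integers $\OO$, uniformizer $\varpi$ and residue field $\F$. The cyclotomic character $\chi$ has Hodge--Tate weight $1$ and is identified with the character $z|z|$ of $\Q_\ell^\times$. We put
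\[
G=\mathrm{PGL}_2(\Q_\ell),\quad K=\mathrm{PGL}_2(\Z_\ell),\quad T_0=\mat{\Z_\ell^\times}{0}{0}{1},\quad t=\mat{\ell}{0}{0}{1},\quad w=\mat{0}{1}{1}{0}.
\]
For a continuous character $\delta\colon\Q_\ell^\times\to E^\times$, let $B(\delta)$ be the space of locally analytic functions $\phi$ on $\Q_\ell$ such that $\delta(z)^2\phi(1/z)$ extends analytically to $z=0$. The group $G$ acts by
\begin{equation}\label{eq:action}
\Big(\mat{a}{b}{c}{d}\phi\Big)(z)=\delta\Big(\frac{(a-cz)^2}{ad-bc}\Big)\,\phi\Big(\frac{dz-b}{a-cz}\Big).
\end{equation}
The polynomials of degree at most $2n$ in $B(z^n)$ form the self-dual algebraic representation $W_n=\mathrm{Sym}^{2n}\otimes\det^{-n}$.

For an open subgroup $K_1\subseteq K$, write $\Lambda(K_1)=\OO[\![K_1]\!][1/\ell]$. Let $K'=\exp(\ell^m\mathfrak{sl}_2(\Z_\ell))\subseteq K$, with $m\geq2$. The ring $\Lambda(K')$ is a noetherian domain. For a finitely generated $\Lambda(K)$-module $Q$ we set $\rk Q=[K:K']^{-1}\operatorname{rank}_{\Lambda(K')}Q$, which does not depend on $m$. The next lemma is essentially due to Fu \cite{Fu}, building on Ardakov--Wadsley \cite{AW}. We include a proof that covers every $\ell$.

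\begin{lemma}\label{lem:count}
For $Q$ and $K_1$ as above, $\dim\Hom_{\Lambda(K_1)}(Q,W_n)=[K:K_1]\rk(Q)\,(2n+1)+O(1)$.
\end{lemma}
\begin{proof}
We may assume that $K'\subseteq K_1$. We first show that a non-zero $\lambda\in\OO[\![K']\!]$ has kernel of bounded dimension on the $W_n$.

Let $\partial=d/dz$. The standard basis of $\mathfrak{sl}_2$ acts on $W_n$ through the operators $-\partial$, $2\nu-2z\partial$ and $z^2\partial-2\nu z$, evaluated at $\nu=n$. If $Y$ is one of them, then $\exp(\ell^mY)-1$ is divisible by $\ell$ in the completed Weyl algebra $\OO\langle\nu,z,\partial\rangle$. As $\lambda$ is a power series in the three corresponding elements of $\OO[\![K']\!]$, it acts on $W_n$ as $A(n)$ for some $A(\nu)\in\OO\langle\nu,z,\partial\rangle$. We have $A\neq0$, because the matrix coefficients of the $W_n$ span a dense subspace of the continuous functions on $K'$. The coefficients of $A$ have finitely many common zeros in $\Z_\ell$. So $A=a(\nu)A_1$, where $a$ is a non-zero polynomial and $A_1(c)\ne0$ for every $c\in\Z_\ell$.

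Let $d(c)$ be the largest $j$ for which the coefficient of $\partial^j$ in $A_1(c)$ has maximal Gauss norm. This function is locally constant on $\Z_\ell$, hence bounded. Work over the completion of $E(z)$ for the Gauss norm. After division by that coefficient, $A_1(c)$ is integral, and monic of order $d=d(c)$ modulo $\varpi$. Successive approximation gives $\partial^d=A_2A_1(c)+\sum_{j<d}b_j(z)\partial^j$. The polynomials killed by $A_1(c)$ therefore satisfy a linear differential equation of order $d$, and span a space of dimension at most $d$. This proves the claim. Applying it to annihilators of generators, we obtain the lemma for modules that are torsion over $\Lambda(K')$.

The group $K_1$ has no non-trivial finite normal subgroup, so $\Lambda(K_1)$ is prime \cite{AB} and its ring of fractions $\operatorname{Frac}(\Lambda(K'))\otimes_{\Lambda(K')}\Lambda(K_1)$ is simple artinian. Put $i=[K_1:K']$ and $j=\operatorname{rank}_{\Lambda(K')}Q$. The modules $Q^i$ and $\Lambda(K_1)^j$ become isomorphic over this ring. Clearing denominators, we get maps between them in both directions with torsion cokernels. Hence $i\dim\Hom(Q,W_n)=j(2n+1)+O(1)$.
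\end{proof}

Let $\mathcal C$ be the category of Pontryagin duals of smooth admissible representations of $G$ on torsion $\OO$-modules. Its objects are finitely generated over $\OO[\![K]\!]$, and they include the duals of unit balls of admissible unitary Banach representations. In the rest of this section, $V$ is an absolutely irreducible two-dimensional representation of $G_{\Q_\ell}$ with determinant $\chi$. We write $D(V)$ and $D_\rig(V)$ for its $(\varphi,\Gamma)$-modules and $\Pi(V)$ for the associated irreducible Banach representation of $G$. We identify $T_0$ with $\mathrm{Gal}(\Q_\ell(\mu_{\ell^\infty})/\Q_\ell)$.

\begin{theorem}\label{thm:LL}
The following statements hold for every prime $\ell$.
\begin{enumerate}
\item \textup{(\cite[II.3 and IV.4]{Col1}, \cite{CDP})} There is a natural map $\Res\colon\Pi(V)^*\to D^\natural(V)\subseteq D(V)$, which induces a $T_0$-equivariant isomorphism
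\[
(\Pi(V)^*)^{t=1}\cong D(V)^{\psi=1}\cong H^1_\Iw(\Q_\ell,V).
\]
For $Q\in\mathcal C$ of finite length, the analogous map on $Q^{t=1}$ has finite kernel, so $Q^{t=1}$ is finitely generated over $\OO[\![T_0]\!]$.
\item \textup{(\cite{Pas}, \cite[Theorems 1.2, 1.3 and Sections 6--7]{PT})} The blocks of $\mathcal C$ are indexed by residual pseudo-characters of $G_{\Q_\ell}$. The pseudo-deformation ring $R$ with determinant $\chi$ acts functorially on the objects $Q$ of the corresponding block, and $Q/\m_RQ$ has finite length. Let $\tau(g)$ denote the action of the universal trace of $g\in G_{\Q_\ell}$. On a character $\eta\circ\det$ of $G$ it equals $\eta(g)(1+\chi(g))$. An admissible unitary Banach representation satisfies $\tau(g)=\tr(g|V)$ for all $g$ if and only if it is a finite direct sum of copies of $\Pi(V)$.
\item \textup{(\cite{BB})} Suppose that $V$ is crystalline, with Hodge--Tate weights $-n$ and $n+1$ and distinct Frobenius eigenvalues. Let $\pi$ be the associated unramified principal series. Then $\Pi(V)$ is the universal unitary completion of $W_n\otimes\pi$.
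\end{enumerate}
\end{theorem}

\begin{defn}
We denote by $H(V)$ the space of $T_0$-coinvariants of $(\Pi(V)^*)^{t=1}$.
\end{defn}
Since $H^2_\Iw(\Q_\ell,V)=0$, we have $H(V)\cong H^1(\Q_\ell,V)$, which has dimension two. The element $w$ normalizes $t^{\Z}$ and $T_0$, so it acts on $H(V)$ as an involution.

Now let $\ell=p$. Let $\Rob$ be the Robba ring, and identify $\Rob^+$ with the distributions on $\Z_p$ by the Amice transform. We consider characters $\delta$ with $v_p(\delta(p))>0$ of one of the following two types, where $n\geq0$:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\delta z^{n+1}$ is locally constant;
\item $\delta z^{-n}$ is unramified and $v_p(\delta(p))<n$.
\end{enumerate}

\begin{theorem}[\cite{Col2}, \cite{BB}, \cite{LXZ}]\label{thm:tri}
Let $\delta$ be of type \textup{(a)} or \textup{(b)}, and let $\iota\colon B(\delta)\to\Pi(V)$ be a non-zero continuous $G$-equivariant map. There is an exact sequence
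\[
0\longrightarrow\Rob(\delta\chi)\longrightarrow D_\rig(V)\longrightarrow\Rob(\delta^{-1})\longrightarrow0
\]
such that, for $\mu\in\Pi(V)^*$, the image of $\Res\mu$ in $\Rob(\delta^{-1})$ is the restriction of $\mu\circ\iota$ to $\Z_p$.
\end{theorem}
In the notation of these references, $s=(\delta\chi,\delta^{-1},\infty)$ is a non-exceptional point of $\mathscr S_\irr$. The map $\iota$ extends to the universal unitary completion $\Pi(s)$ of $B(\delta)$, which is the irreducible representation $\Pi(V(s))$. Hence $V\cong V(s)$, and the stated compatibility is the diagram \cite[(1.4)]{LXZ}.

Let $e_\delta\in B(\delta)$ be the function equal to $\delta$ on $\Z_p^\times$ and to $0$ elsewhere. By \eqref{eq:action}, it is fixed by $T_0$ and $we_\delta=\delta(-1)e_\delta$.

\begin{lemma}\label{lem:functional}
In the situation of Theorem~\ref{thm:tri}, the linear form $u_\iota\colon\mu\mapsto\mu(\iota e_\delta)$ on $H(V)$ is non-zero, and $u_\iota\circ w=\delta(-1)u_\iota$.
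\end{lemma}
\begin{proof}
Only the first assertion needs proof. The quotient $\Rob(\delta^{-1})/\Rob^+(\delta^{-1})$ is the space of locally analytic functions on $\Z_p$, with $(\psi\phi)(z)=\delta(p)\phi(pz)$. As $|\delta(p)|<1$, it has no non-zero $\psi$-invariant. So $\Rob(\delta^{-1})^{\psi=1}$ is the space of distributions $\mu$ on $\Z_p$ with $\psi\mu=\delta(p)^{-1}\mu$. By Theorem~\ref{thm:tri}, $u_\iota$ is the composite
\[
H^1(\Q_p,V)=(D(V)^{\psi=1})_{T_0}\longrightarrow(\Rob(\delta^{-1})^{\psi=1})_{T_0}\xrightarrow{\ \mu\mapsto\mu(e_\delta)\ }E.
\]
The middle term embeds in $H^1(\Rob(\delta^{-1}))$. Moreover $H^2(\Rob(\delta\chi))=0$, since $\delta$ is not of the form $z^i$ with $i\geq0$. The first arrow is therefore surjective.

For $0\leq i\leq v_p(\delta(p))$, the characters $\delta$ and $z^i$ of $\Z_p^\times$ are distinct. Choose a measure $\nu$ on $\Z_p^\times$ that kills these $z^i$ and satisfies $\nu(e_\delta)=1$. Then $\mu=\sum_{j\geq0}\delta(p)^{-j}\varphi^j\nu$ converges, $\psi\mu=\delta(p)^{-1}\mu$ and $\mu(e_\delta)=1$. So the second arrow is non-zero.
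\end{proof}

\section{\texorpdfstring{$\ell$}{l}-adic families of modular symbols}\label{sec:symbols}
In this section and the next, $N$ is any positive integer prime to $\ell$. Let $\Gamma\subseteq\mathrm{PGL}_2(\Z[1/\ell])$ be the subgroup of matrices that are upper triangular modulo $N$, so that $G=\Gamma K$. Let $\Delta_0$ be the group of divisors of degree zero on $\mathbb P^1(\Q)$.

\begin{defn}
We denote by $\HH$ the space of functions $\Phi\colon\Delta_0\times G\to E$, additive in the first variable and continuous in the second, such that $\Phi(\gamma D,\gamma g)=\Phi(D,g)$ for $\gamma\in\Gamma$. We denote by $M$ the $\OO$-dual of its unit ball.
\end{defn}
This is the compactly supported completed cohomology of tame level $\Gamma_0(N)$. Under right translation it is an admissible unitary representation of $G$, and $M[1/\ell]=\Lambda(K)\otimes_{\Z[\Gamma\cap K]}\Delta_0$. The action of $G$ commutes with the Hecke operators $T_q$ for $q\nmid N\ell$, and with the Atkin--Lehner involution
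\[
(w_N\Phi)(D,g)=\Phi(\sigma_ND,\sigma_Ng),\qquad \sigma_N=\mat{0}{-1}{N}{0}.
\]

Let $K_0(\ell^a)\subseteq K$ be the subgroup that is upper triangular modulo $\ell^a$, and put $S_n(\ell^a)=\Hom_{K_0(\ell^a)}(W_n,\HH)$. This is the space of classical modular symbols of weight $k=2n+2$, level $\Gamma_0(N\ell^a)$ and sign $(-1)^n$. As a Hecke module it is the sum of $S_k(\Gamma_0(N\ell^a))$ and an Eisenstein part of bounded dimension, and $T_q$ acts on an eigenform $f$ by $a_q(f)q^{-n}$. More precisely, let $f$ be a newform of trivial character and level $N_0\ell^a$, with $N_0\mid N$. By Eichler--Shimura theory, the locally algebraic vectors of $\HH$ that belong to $f$ form a sum of copies of $W_n\otimes\pi_{f,\ell}$, one for each divisor of $N/N_0$.

\begin{lemma}\label{lem:rank}
A non-zero $K$-equivariant endomorphism of $M$ has rank at least $cn$ on $S_n(1)$, for some $c>0$ and all large $n$.
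\end{lemma}
\begin{proof}
By Lemma~\ref{lem:count} applied to $M$ and to the cokernel, it suffices to prove that $M[1/\ell]$ is torsion-free over $\Lambda'=\Lambda(K')$. The group $\Gamma'=\Gamma_0(N)\cap\Gamma(\ell^m)$ is free, say on $\gamma_1,\dots,\gamma_r$, and it is dense in $K'$. Its dualizing module $\Delta_0$ has $r$ generators and one relation, with coefficients $\gamma_i-1$. The transpose of $Q=\Lambda'\otimes_{\Z[\Gamma']}\Delta_0$ is therefore the trivial module $E$. So the torsion submodule of $Q$ is $\mathrm{Ext}^1_{\Lambda'}(E,\Lambda')$ (see \cite[Section~1]{Jan}), which vanishes because $K'$ is a Poincar\'e group of dimension $3$. Finally, $M[1/\ell]$ is a direct summand of $\Lambda(K)\otimes_{\Lambda'}Q$.
\end{proof}

Let $\TT$ be the closed $\OO$-subalgebra of $\mathrm{End}_G(M)$ generated by the $T_q$. By Lemma~\ref{lem:rank} it acts faithfully on classical cusp forms, so it is the usual big Hecke algebra. It is reduced, $\OO$-flat, noetherian and semi-local. It carries a pseudo-character $\tr\colon G_\Q\to\TT$ of determinant $\chi$, unramified outside $N\ell$, with $\tr(\mathrm{Frob}_q)=T_q$.

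Put $X=\Spec\TT[1/\ell]$. By a point of $X$ we mean a closed point. A point $x$ has a semisimple Galois representation $V_x$ and an eigenspace $\HH[x]$. Let $X^\irr$ be the open subset on which $V_x|_{G_{\Q_\ell}}$ is absolutely irreducible. For $x\in X^\irr$, the notations $\Pi(V_x)$ and $H(V_x)$ refer to this restriction.

For a closed subset $Y\subseteq X$ with ideal $I\subseteq\TT$, put $d(Y)=\rk(M/IM)[1/\ell]$. By Lemma~\ref{lem:count}, for each fixed $a\geq0$,
\begin{equation}\label{eq:density}
\dim S_n(\ell^a)[I]=[K:K_0(\ell^a)]\,d(Y)\,(2n+1)+O(1).
\end{equation}
Up to a bounded error, the left-hand side counts with multiplicity the cuspidal eigenforms of weight $2n+2$ and level $N\ell^a$ that lie on $Y$. It is essential that $d(Y)$ does not depend on $a$. By Lemma~\ref{lem:rank},
\begin{equation}\label{eq:proper}
d(Y)<d(X)\quad\text{if }Y\neq X.
\end{equation}
A cuspidal eigenform of level $N$ outside $X^\irr$ is ordinary at $\ell$, and the number of ordinary forms is bounded independently of the weight \cite[Section~7.2]{Hid}. Hence
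\begin{equation}\label{eq:red}
d(X\smallsetminus X^\irr)=0.
\end{equation}

\begin{proposition}\label{prop:LG}
We have $\tau(g)=\tr(g)$ on $M$ for all $g\in G_{\Q_\ell}$. Consequently, $M/\m M$ has finite length for every maximal ideal $\m$ of $\TT$, and for $x\in X^\irr$ there is an integer $m(x)$ with $\HH[x]\cong\Pi(V_x)^{m(x)}$.
\end{proposition}
\begin{proof}
We follow Pan \cite[Section~3.5]{Pan}. Let $f$ be a cuspidal eigenform of level $N$ that is not ordinary at $\ell$, and whose Hecke polynomial at $\ell$ has distinct roots. By Theorem~\ref{thm:LL}(3), every copy of $W_n\otimes\pi_{f,\ell}$ belonging to $f$ lies in a copy of $\Pi(V_f)$. It is therefore killed by $\tau(g)-\tr(g)$. The remaining forms contribute $o(n)$ to $\dim S_n(1)$, by Hida's bound and by the equidistribution of the eigenvalues of $T_\ell$ \cite{Ser}. So $\tau(g)=\tr(g)$ by Lemma~\ref{lem:rank}. The rest follows from Theorem~\ref{thm:LL}(2).
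\end{proof}

\begin{proposition}\label{prop:dim}
The dimension of $X$ is at most $2$.
\end{proposition}
\begin{proof}
The number of CM forms of level $N$ is bounded in each weight. By \eqref{eq:density} and \eqref{eq:proper}, every irreducible component of $X$ thus contains the point $x$ of a non-CM cusp form of level $N$. The tangent space at $x$ embeds in $H^1(G_{\Q,N\ell},\ad^0V_x)$, and $H^1_f(\Q,\ad^0V_x)=0$ by \cite[Theorem~B]{NT1}. So its dimension is at most
\[
\sum_{q\mid N\ell}\dim\frac{H^1(\Q_q,\ad^0V_x)}{H^1_f(\Q_q,\ad^0V_x)}=\sum_{q\mid N\ell}\dim H^1_f(\Q_q,\ad^0V_x(1)).
\]
The local components of a cusp form are generic, so $H^0(\Q_q,\ad^0V_x(1))=0$. The terms with $q\neq\ell$ are therefore $0$, and the term with $q=\ell$ is $2$.
\end{proof}

\section{\texorpdfstring{$\ell$}{l}-adic family of central periods}\label{sec:periods}
We keep the notation of Section~\ref{sec:symbols}.

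\begin{defn}
Put $P=(M^{t=1})_{T_0}[1/\ell]$. The winding element is the linear form $\xi\colon\Phi\mapsto\Phi(\{\infty\}-\{0\},1)$ on $\HH$.
\end{defn}
The element $t\in\Gamma$ fixes $0$ and $\infty$, so $\xi\in M^{t=1}$. We also write $\xi$ for its class in $P$, and $\xi(x)$ for its image in the fibre $P(x)$. The involutions $w$ and $w_N$ act on $P$, and commute with each other and with $\TT$. Since $\sigma_N\in wT_0$ exchanges $0$ and $\infty$, we have
\begin{equation}\label{eq:FE}
w\xi=-w_N\xi\quad\text{in }P.
\end{equation}

\begin{lemma}\label{lem:control}
The module $P$ is finitely generated over $\TT[1/\ell]$. For $x\in X^\irr$, restriction to $\HH[x]$ induces an isomorphism $P(x)\cong H(V_x)^{m(x)}$.
\end{lemma}
\begin{proof}
A smooth vector fixed by $t$ is fixed by both unipotent subgroups, hence by $\mathrm{SL}_2(\Q_\ell)$. So, for $Q\in\mathcal C$, the module $Q_t=Q/(t-1)Q$ is a quotient of $Q$ in $\mathcal C$ on which $G$ acts through a finite abelian group. In particular it is finitely generated over $\OO$.

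Let $I$ be an ideal of $\TT$ with $r$ generators, and let $Q$ be the kernel of the resulting map $M^r\to IM$. By the snake lemma, the kernel and the cokernel of
\begin{equation}\label{eq:control}
M^{t=1}/IM^{t=1}\longrightarrow(M/IM)^{t=1}
\end{equation}
embed $\TT$-linearly in $Q_t$ and $(IM)_t$, respectively.

If $I$ is maximal, the target of \eqref{eq:control} is finitely generated over $\OO[\![T_0]\!]$, by Proposition~\ref{prop:LG} and Theorem~\ref{thm:LL}(1). So is the source. By the topological Nakayama lemma, $M^{t=1}$ is finitely generated over $\TT[\![T_0]\!]$, which proves the first assertion.

Now let $I$ be the ideal of $x\in X^\irr$. The spaces $Q_t[1/\ell]$ and $(IM)_t[1/\ell]$ are sums of characters of $G$ on which $\tau=\tr$. By Theorem~\ref{thm:LL}(2), their supports do not meet $X^\irr$. The kernel and cokernel of \eqref{eq:control} are killed by $I$, so they vanish after inverting $\ell$. Taking $T_0$-coinvariants gives the second assertion.
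\end{proof}

Let $f$ be a newform of weight $k=2n+2$, trivial character and level $N_0\ell^a$ with $N_0\mid N$. Assume that its point $x$ lies in $X^\irr$. Apply Proposition~\ref{prop:LG} in tame level $N_0$, where $W_n\otimes\pi_{f,\ell}$ occurs once. We find that $W_n\otimes\pi_{f,\ell}$ is the space of locally algebraic vectors of $\Pi(V_x)$. Thus, in tame level $N$,
\begin{equation}\label{eq:new}
m(x)\geq1,\quad\text{with equality if and only if }N_0=N.
\end{equation}
Let $\phi_f\in\Pi(V_x)$ be the tensor product of $z^n\in W_n$ and a new vector of $\pi_{f,\ell}$. It is fixed by $T_0$, so evaluation at $\phi_f$ is a linear form $u_f$ on $H(V_x)$. Let $\varepsilon_\ell(f)$ be the Atkin--Lehner eigenvalue of $f$ at $\ell$, which is $1$ if $a=0$.

\begin{lemma}\label{lem:classical}
The form $u_f$ is non-zero, and $u_f\circ w=(-1)^n\varepsilon_\ell(f)u_f$. If $N_0=N$, then $u_f(\xi(x))=0$ if and only if $L(f,k/2)=0$.
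\end{lemma}
\begin{proof}
We have $w\phi_f=(-1)^n\varepsilon_\ell(f)t^a\phi_f$, which gives the sign. If $N_0=N$, then $\xi(\phi_f)$ is the value of the modular symbol of $f$ on $\{\infty\}-\{0\}$ and $z^n$. This is the algebraic part of $L(f,k/2)$, up to a non-zero factor.

By \cite[Theorem~B]{FH} there is a quadratic character $\eta$, trivial on $\Q_\ell^\times$, with $L(f\otimes\eta,k/2)\neq0$. Indeed, we may take $\eta$ trivial at all primes dividing $N\ell$, and choose its parity so that the root number is $+1$. The newform $f\otimes\eta$ has the same Galois representation at $\ell$ as $f$, and gives the same form $u_f$ up to a scalar. By the previous paragraph, applied in the tame level of $f\otimes\eta$, this form is non-zero.
\end{proof}

For $\varepsilon=\pm1$, let $X^\varepsilon$ be the set of $x\in X^\irr$ such that $m(x)=1$ and $w_N$ acts on $\HH[x]$ by $\varepsilon$. By \eqref{eq:new}, a newform of level $N\ell^a$ in $X^\irr$ lies in $X^+$ or in $X^-$.

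\begin{proposition}\label{prop:line}
The set $X^\varepsilon$ is open in $X$. Over it, $P^{w=-\varepsilon}$ is a line bundle and $\xi$ is a section of this bundle. Moreover, for $x\in X^\varepsilon$:
\begin{enumerate}
\item if $u$ is a non-zero linear form on $H(V_x)$ with $u\circ w=-\varepsilon u$, then $u(\xi(x))=0$ if and only if $\xi(x)=0$;
\item if $x$ comes from a newform $f$ of weight $k$ and root number $+1$, then $L(f,k/2)=0$ if and only if $\xi(x)=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Fix a sign $\pm$. By Lemmas~\ref{lem:control} and~\ref{lem:classical}, the support of $P^{w=\pm1}$ contains the points of $X^\irr$ that come from forms of level dividing $N$ with $(-1)^n=\pm1$. These points are Zariski-dense in $X$, by \eqref{eq:density}--\eqref{eq:red}. The support is closed, so it is all of $X$. Hence, for every $x\in X^\irr$, we have $m(x)\geq1$ and both eigenspaces of $w$ on the plane $H(V_x)$ are lines.

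It follows that $X^\varepsilon$ is defined in $X^\irr$ by the open conditions $\dim P(x)\leq2$ and $P^{w_N=-\varepsilon}(x)=0$. On this reduced scheme all fibres of $P^{w=-\varepsilon}$ are lines, and $w\xi=-\varepsilon\xi$ by \eqref{eq:FE}. This proves the first assertions and (1).

In (2), the root number is $(-1)^{n+1}\varepsilon_\ell(f)\varepsilon$. It equals $+1$ exactly when $u_f\circ w=-\varepsilon u_f$. So (2) follows from (1) and Lemma~\ref{lem:classical}.
\end{proof}

\section{The winding element and change of prime}\label{sec:switch}
By Proposition~\ref{prop:line}(2), the vanishing of a central value of sign $+1$ is a Zariski-closed condition for every $\ell$ at once. We use this to move from one prime to another. Call a set of newforms \emph{sparse} if the number of its elements of weight $k$ is bounded independently of $k$. Let $\Sigma_N$ be the set of newforms of level $N$, trivial character and root number $+1$ whose central $L$-value vanishes.

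\begin{lemma}\label{lem:base}
The set $\Sigma_1$ is sparse.
\end{lemma}
\begin{proof}
Take $\ell=5$ and $N=1$, and let $\omega$ be the reduction of $\chi$. The mod $5$ representations of level one eigenforms are sums of powers of $\omega$. So the residual pseudo-characters of $\TT$ are among $1+\omega$ and $\omega^2+\omega^3$. The $j$-th Fourier coefficients of $\Delta$ and of $E_4\Delta$ are both congruent to $j\sum_{i\mid j}i$ modulo $5$. Hence these two forms are not ordinary at $5$, and their self-dual twists realize the two pseudo-characters. Both forms are positive on the imaginary axis, so their central values are non-zero.

Let $\m$ be a maximal ideal of $\TT$. The class number of $\Q(\mu_5)$ is one, and Kummer theory gives $\dim H^1(G_{\Q,5},\F(\omega^{\pm1}))=1$. By \cite[Proposition~1.5.1 and Theorem~1.5.5]{BC}, the reducibility ideal of $\TT_\m$ is principal. The quotient by this ideal is generated by the values of one character unramified outside $5$. So $\TT_\m$ is a quotient of $\OO[\![Y_1,Y_2]\!]$.

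We claim that $d(V(\q))=0$ for every prime $\q\not\ni5$ of $\TT_\m$ with $\dim\TT_\m/\q\leq2$. Choose $b\in\m$ such that $\TT_\m/(\q,\varpi,b)$ is artinian. Put $Q=M_\m/(\q,\varpi)M_\m$, and let $K'_r$ be the subgroup of $5^r$-th powers in $K'$. By Proposition~\ref{prop:LG}, $Q/bQ$ has finite length. The $K'_r$-invariants of an irreducible smooth mod $5$ representation of $G$ have dimension $O(5^r)$ \cite{Mor}, so the same bound holds for $(Q/bQ)_{K'_r}$. Let $J$ be the maximal ideal of $\F[\![K']\!]$, and choose $e$ with $b^eQ\subseteq JQ$. Since $J^{3\cdot5^r}$ kills $Q_{K'_r}$, so does $b^{3e5^r}$. Therefore $\dim Q_{K'_r}=O(5^{2r})$. If $M_\m/\q M_\m$ had positive rank, this dimension would be at least a positive constant times $[K':K'_r]=5^{3r}$. This proves the claim.

By \eqref{eq:density} and \eqref{eq:proper} we have $d(\Spec\TT_\m[1/5])>0$. So $\dim\TT_\m\geq3$, and $\TT_\m\cong\OO[\![Y_1,Y_2]\!]$. The claim now shows that $d$ vanishes on every proper closed subset of $\Spec\TT_\m[1/5]$. The open set $\{x\in X^+:\xi(x)\neq0\}$ contains $\Delta$ and $E_4\Delta$, so $d$ vanishes on its complement. This complement contains $\Sigma_1$ by Proposition~\ref{prop:line}(2), and we conclude by \eqref{eq:density}.
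\end{proof}

\begin{proposition}\label{prop:sparse}
The set $\Sigma_N$ is sparse for every $N\geq 1$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:base} and induction, it suffices to prove the following: if $\ell\nmid N$ and $\Sigma=\Sigma_{N\ell^a}$ is not sparse, then $\Sigma_N$ is not sparse. We work with the space $X$ attached to $\ell$ and $N$.

Let $Y\subseteq X$ be minimal among the closed subsets such that $\Sigma\cap Y$ is not sparse. Then $Y$ is irreducible, and $\Sigma\cap U$ is not sparse for any non-empty open $U\subseteq Y$. In particular, $\Sigma\cap Y$ is dense in $Y$. By \eqref{eq:density} and \eqref{eq:red}, $Y$ meets $X^\irr$. Hence $U=Y\cap X^\varepsilon$ is non-empty for some $\varepsilon$. By Proposition~\ref{prop:line}, $\xi$ vanishes on $\Sigma\cap U$, and therefore at every point of $U$.

Since $\Sigma\cap U$ is not sparse, \eqref{eq:density} in level $N\ell^a$ gives $d(Y)>d(Y\smallsetminus U)$. Now apply \eqref{eq:density} with $a=0$. The number of cuspidal eigenforms of weight $k$ and level dividing $N$ that lie in $U$ tends to infinity with the even integer $k$. By \eqref{eq:new} these forms are new of level $N$, and their root number is $(-1)^{k/2}\varepsilon$. When this sign is $+1$, they belong to $\Sigma_N$ by Proposition~\ref{prop:line}(2).
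\end{proof}

\begin{corollary}\label{cor:nonzero}
For every $\ell$ and every $N$ prime to $\ell$, the section $\xi$ does not vanish identically on any non-empty open subset of $X^\varepsilon$.
\end{corollary}
\begin{proof}
By \eqref{eq:density}, \eqref{eq:proper} and \eqref{eq:new}, the newforms of level $N$ and root number $+1$ in such a subset form a set that is not sparse. One of them lies outside $\Sigma_N$.
\end{proof}

\section{Specialization at \texorpdfstring{$\theta$}{theta}-critical points}\label{sec:theta}
From now on $\ell=p$. Let $\W$ be the rigid space of characters of $\Z_p^\times$. For $\lambda\in\W$, formula \eqref{eq:action} defines an action of $K_0(p)$ on the locally analytic functions on $\Z_p$. Let $\mathscr D_\lambda$ be the dual, and put $\Symb(\lambda)=\Hom_{\Gamma\cap K_0(p)}(\Delta_0,\mathscr D_\lambda)$. These are Stevens's overconvergent modular symbols of weight $\lambda^2$ and sign $\lambda(-1)$, with $T_q$ divided by $\lambda(q)$.

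The finite-slope eigensystems of the $T_q$ and $U_p$ on these spaces form an eigencurve $\EC\to\W$. Squaring is an isomorphism from each component of $\W$ onto its image. Over each component, $\EC$ is thus a union of irreducible components of the Coleman--Mazur--Buzzard eigencurve, including all cuspidal ones of trivial tame character \cite[Section~3]{Bel}. The eigenvalues of the $T_q$ give a homomorphism $\TT\to\OO(\EC)$, and hence a map $y\mapsto x(y)$ from $\EC$ to $X$.

Let $y\in\EC$ have weight $\lambda$ and $U_p$-eigenvalue $\alpha$. Define a character $\delta_y$ of $\Q_p^\times$ by $\delta_y|_{\Z_p^\times}=\lambda$ and $\delta_y(p)=\alpha$. As $G=\Gamma K_0(p)$, an eigensymbol $\Phi$ at $y$ gives a $K_0(p)$-equivariant map from the locally analytic functions on $\Z_p$ to $\HH$. The representation $B(\delta_y)$ is the cokernel of $U_p-\alpha$ on the compact induction of this space of functions \cite[Section~2]{KS}. So $\Phi$ extends to a $G$-equivariant map $\iota_\Phi\colon B(\delta_y)\to\HH[x(y)]$. The $p$-adic $L$-function of $\Phi$, centred at $s=0$, is
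\begin{equation}\label{eq:L}
L(\Phi,s)=\int_{\Z_p^\times}\lambda(z)\langle z\rangle^s\,d\Phi(\{\infty\}-\{0\})=\xi\big(\iota_\Phi(e_{\delta_y}\langle z\rangle^s)\big).
\end{equation}

\begin{defn}
In this article, a point $y\in\EC$ is called $\theta$-critical if its weight is $\lambda=z^n\eta$, with $n\geq0$ and $\eta$ of finite order with $\eta^2\neq1$, and its slope $v_p(\alpha)$ is greater than $2n+1$.
\end{defn}

\begin{theorem}\label{thm:theta}
Let $y$ be a $\theta$-critical point of weight $\lambda$, and put $x=x(y)$. Assume that $x\in X^\varepsilon$ with $\varepsilon=\lambda(-1)$, and that $\xi(x)\neq0$. Then, for every non-zero eigensymbol $\Phi$ at $y$, the function $L(\Phi,s)$ has a simple zero at $s=0$.
\end{theorem}
\begin{proof}
Write $\delta=\delta_y=z^n\delta_0$, with $\delta_0$ locally constant, and put $\delta'=\delta z^{-2n-1}$. The operator $\partial^{2n+1}$ is a $G$-equivariant surjection $B(\delta)\to B(\delta')$, whose kernel consists of the functions that are locally polynomial of degree at most $2n$ (see \cite{ST}). As $\delta_0^2$ is ramified, this kernel is irreducible. The smooth intertwining operator identifies it with the corresponding subspace of $B(\delta'')$, where $\delta''=z^n|z|^{-1}\delta_0^{-1}$. In the latter space,
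\[
\sum_{i=0}^{p-1}\mat{p}{i}{0}{1}\mathbf 1_{\Z_p}=\delta''(p)\mathbf 1_{\Z_p},\qquad v_p(\delta''(p))=2n+1-v_p(\alpha)<0.
\]
So the kernel has no non-zero map to a unitary representation. It follows that $\iota_\Phi=\iota'\circ\partial^{2n+1}$ for a non-zero map $\iota'\colon B(\delta')\to\HH[x]\cong\Pi(V_x)$. Differentiating the test function in \eqref{eq:L}, we get
\[
L(\Phi,s)=\prod_{j=-n}^{n}(s+j)\cdot\xi\big(\iota'(e_{\delta'}\langle z\rangle^s)\big).
\]
Hence $L(\Phi,0)=0$ and $L'(\Phi,0)=(-1)^n(n!)^2\,u_{\iota'}(\xi(x))$.

We have $v_p(\delta'(p))=v_p(\alpha)-2n-1>0$, so $\delta'$ is of type (a). Moreover $\delta'(-1)=-\lambda(-1)=-\varepsilon$. By Lemma~\ref{lem:functional}, the form $u_{\iota'}$ is non-zero and $u_{\iota'}\circ w=-\varepsilon u_{\iota'}$. Proposition~\ref{prop:line}(1) now gives $u_{\iota'}(\xi(x))\neq0$.
\end{proof}

To find points to which this applies, we use the geometry of the eigencurve near the boundary of weight space.

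\begin{theorem}[\cite{HN}, \cite{DY}]\label{thm:halo}
Let $C$ be a non-ordinary irreducible component of $\EC$. Let $\lambda$ lie in the component of $\W$ below $C$, close enough to the boundary. Then the fibre of $C$ over $\lambda$ is infinite, the slopes of its points tend to infinity, and their residue fields have bounded degree over $\Q_p$.
\end{theorem}
Indeed, by the main theorem of \cite{HN}, a component of finite degree is finite over weight space, and by \cite[Section~1]{DY} it is then ordinary. So $C$ has infinite degree. By \cite[Theorem~1.2]{DY}, over a boundary annulus the eigencurve is a disjoint union of finite flat pieces, and in each fibre the slopes, counted with multiplicity, tend to infinity and form finitely many arithmetic progressions. Thus $C$ meets infinitely many pieces, and each slope has bounded multiplicity. Conjugate points have the same slope, which bounds the degrees.

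\begin{proposition}\label{prop:dense}
Let $C$ be a non-ordinary irreducible component of $\EC$. The Zariski closure $X_C$ of $x(C)$ is an irreducible component of $X$. The images of the $\theta$-critical points of $C$ are Zariski-dense in $X_C$.
\end{proposition}
\begin{proof}
The set $X_C$ is irreducible because $C$ is. By Proposition~\ref{prop:dim}, it suffices to show that the images of the $\theta$-critical points lie in no closed subset of dimension at most $1$.

For each $n\geq0$, choose $\eta$ of large conductor such that $\lambda=z^n\eta$ is as in Theorem~\ref{thm:halo}. The $\theta$-critical points of $C$ over $\lambda$ are infinite in number. Let $A_n\subseteq X$ be their image. By \cite[Theorem~6.3]{Kis}, the $U_p$-eigenvalue of such a point $y$ is a Frobenius eigenvalue on $D_{\mathrm{cris}}(V_{x(y)}\otimes\lambda^{-1}\chi^{-1})$. So at most two of these points have the same image, and $A_n$ is infinite. Its points have bounded degree, and their Hodge--Tate--Sen weights are $-n$ and $n+1$.

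Suppose that all the $A_n$ lie in a closed subset of dimension at most $1$. Then some irreducible curve $V(\q)\subseteq X$ meets both $A_n$ and $A_{n'}$ in infinite sets, for some $n\neq n'$. Let $R$ be the normalization of $\TT/\q$ in a finite extension of its fraction field. If this extension is large enough, the pseudo-character comes from a Galois representation on a projective $R[1/p]$-module of rank two. The determinant of its Sen operator is an analytic function on the rigid generic fibre of $\operatorname{Spf}R$, which is a smooth connected curve \cite[Section~7]{dJ}. The points above $A_n$ have bounded degree, so they lie in one affinoid subdomain. The determinant takes the value $-n(n+1)$ at infinitely many points of this affinoid, and is therefore constant. For the same reason it equals $-n'(n'+1)$, which is a contradiction.
\end{proof}

\section{Variations of orders of vanishing and of \texorpdfstring{$p$}{p}-adic heights}\label{sec:main}
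We return to the Coleman family of the introduction, of slope $h>0$. We treat the two classes of $k$ modulo $2(p-1)$ separately, so we replace $Z$ by one of them.

For $k=2n+2\in Z$, the form $f_k$ defines a point $y_k\in\EC$ of weight $z^n$. The family is a section of the weight map over a closed disc in $\W$. So the $y_k$ lie on one non-ordinary irreducible component $C$, and they lift to one affinoid of its normalization $\widetilde C$. As $0<h<n$, the character $\delta_{y_k}$ is of type (b). By Stevens's control theorem \cite{PS}, the eigensymbols at $y_k$ form a line. For a generator $\Phi_k$ of this line, $L(\Phi_k,s)$ is a non-zero multiple of $L_p(f_k,k/2+s)$. Recall also from \cite{MTT} that, up to a non-zero period,
\begin{equation}\label{eq:interpolation}
L_p(f_k,k/2)=\big(1-p^n/a_p(k)\big)^2L(g_k,k/2).
\end{equation}
The Euler factor is non-zero because $h<n$.

Put $x_k=x(y_k)$. The form $g_k$ is new of level $N$ and not ordinary at $p$, so $x_k\in X^+\cup X^-$. These two open sets are disjoint and $X_C$ is irreducible, so all the $x_k$ lie in the same $X^\varepsilon$. The root number of $g_k$ is $-\lambda(-1)\varepsilon$, where $\lambda$ is the weight of any point of $C$. Define
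\[
U=\{x\in X_C\cap X^\varepsilon:\xi(x)\neq0\}.
\]
By Proposition~\ref{prop:dense}, $X_C\cap X^\varepsilon$ contains a non-empty open subset of $X$. By Corollary~\ref{cor:nonzero}, $U$ is therefore a dense open subset of $X_C$. Choose an element of $\TT$ that vanishes on $X_C\smallsetminus U$ but not on $X_C$. It gives a non-zero analytic function on $\widetilde C$, which has finitely many zeros on any affinoid. Hence
\begin{equation}\label{eq:generic}
x_k\in U\quad\text{for all but finitely many }k\in Z.
\end{equation}

\begin{theorem}\label{thm:order}
For all but finitely many $k\in Z$, we have $\ord_{s=k/2}L_p(f_k,s)=r_k$.
\end{theorem}
\begin{proof}
If the root number is $+1$, this follows from \eqref{eq:generic}, Proposition~\ref{prop:line}(2) and \eqref{eq:interpolation}.

Assume that the root number is $-1$, that is, $\lambda(-1)=\varepsilon$ on $C$. Then $L_p(f_k,k/2)=0$ by \eqref{eq:interpolation}. We first interpolate the derivative over $\widetilde C$. This curve is covered by affinoids $\operatorname{Sp}A$, each finite over an affinoid $\Omega\subseteq\W$ on which the overconvergent symbols have a slope decomposition, say for slopes at most $h'$. The module $\Symb(\Omega)^{\leq h'}$ is finite projective over $\OO(\Omega)$, and its fibre at $\lambda$ injects into $\Symb(\lambda)$ (see \cite[Section~3]{Bel}). Consider the submodule of $\Symb(\Omega)^{\leq h'}\otimes_{\OO(\Omega)}A$ on which the Hecke operators act through their images in $A$. It is non-zero at the generic points of $A$, by the construction of $\EC$. It is a direct summand, because the quotient is torsion-free and $A$ is a product of Dedekind rings. These modules glue to a vector bundle $\mathscr M$ on $\widetilde C$, whose fibre at \emph{every} point is a non-zero space of eigensymbols. The map $\Phi\mapsto L'(\Phi,0)$ is a morphism $\mathscr M\to\OO_{\widetilde C}$.

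By Proposition~\ref{prop:dense}, there is a $\theta$-critical point $y\in C$ with $x(y)\in U$. By Theorem~\ref{thm:theta}, the morphism does not vanish at the points above $y$. The curve $\widetilde C$ is smooth and connected, so the morphism vanishes at only finitely many points of any affinoid. The fibre of $\mathscr M$ above $y_k$ is spanned by $\Phi_k$. Hence $L'(\Phi_k,0)\neq0$ for all but finitely many $k$.
\end{proof}

For the arithmetic consequences, fix $k$ and put $V=V_k$ and $\delta=\delta_{y_k}$. From here on, Iwasawa cohomology is taken over the cyclotomic $\Z_p$-extension, and $\mathfrak a$ is the augmentation ideal of its Iwasawa algebra. We use the following results of Kato \cite[Theorems~12.4, 12.5 and 16.6]{Kat}. The module $H^1_\Iw(\Z[1/p],V)$ is free of rank one. It contains a class $\zeta$ such that:
\begin{enumerate}[label=\textup{(K\arabic*)}]
\item at $\mathfrak a$, the length of $H^2_\Iw(\Z[1/p],V)$ is at most that of $H^1_\Iw(\Z[1/p],V)/(\zeta)$;
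\item the image $\zeta_0\in H^1(\Q,V)$ of $\zeta$ lies in $H^1_f(\Q,V)$ if and only if $L(g_k,k/2)=0$;
\item the component of Perrin-Riou's regulator attached to $a_p(k)$ sends $\loc_p\zeta$ to a non-zero multiple of $L_p(f_k,k/2+s)$.
\end{enumerate}
There is no local term in (K1), because $V|_{G_{\Q_p}}$ is absolutely irreducible.

\begin{theorem}\label{thm:height}
Let $k\in Z$ satisfy $x_k\in U$ and $\ord_{s=k/2}L_p(f_k,s)=r_k$. Then the three assertions of Theorem~\ref{thm:B} hold for $k$.
\end{theorem}
\begin{proof}
We first compare $\zeta$ with $\xi$, as in \cite{Zho} and \cite{CW}. Apply Theorem~\ref{thm:tri} to $\iota_{\Phi_k}$, and consider
\[
\Log\colon D(V)^{\psi=1}\longrightarrow\Rob(\delta^{-1})^{\psi=1}\xrightarrow{\ 1-\varphi\ }\Rob^+(\delta^{-1})^{\psi=0}.
\]
The second arrow is restriction of distributions to $\Z_p^\times$. Up to a non-zero constant, $\Log$ is the component of the regulator that appears in (K3) (see \cite{Berg}). It is injective. Indeed, $D(V)^{\psi=1}$ lies in the overconvergent module $D^\dagger(V)$, which is irreducible and so injects into $\Rob(\delta^{-1})$. And $1-\varphi$ is injective because $\delta(p)=a_p(k)$, of complex absolute value $p^{(k-1)/2}$, is not an integral power of $p$.

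By Theorem~\ref{thm:LL}(1), the restriction of $\xi$ to $\HH[x_k]\cong\Pi(V)$ defines a class in $H^1_\Iw(\Q_p,V)$. By Theorem~\ref{thm:tri} and \eqref{eq:L}, its image under $\Log$ is $L(\Phi_k,s)$. By (K3) and injectivity, this class is a non-zero multiple of $\loc_p\zeta$. Hence $\loc_p\zeta_0$ is a non-zero multiple of $\xi(x_k)$, and it is non-zero.

It follows that $\zeta$ generates $H^1_\Iw(\Z[1/p],V)$ at $\mathfrak a$. By (K1), $H^2_\Iw(\Z[1/p],V)$ vanishes at $\mathfrak a$. By Poitou--Tate duality and the self-duality of $V$, the dual fine Selmer group embeds in this module after inverting $p$. This proves (3).

For $q\neq p$, the local cohomology of $V$ at $q$ vanishes by purity. So $H^1(G_{\Q,Np},V)$ is the line spanned by $\zeta_0$. By (K2) and \eqref{eq:interpolation}, $H^1_f(\Q,V)$ is zero if $r_k=0$, and is this line if $r_k=1$. This proves (1).

For (2) we may assume that $r_k=1$. Let $\widetilde V=V\otimes\langle\chi\rangle^s$ be the first-order cyclotomic deformation of $V$, over $E[s]/(s^2)$. Consider the Selmer complex with local condition $\Rob(\delta\chi)$ at $p$. Its first cohomology group is $H^1_f(\Q,V)$. The height pairing is the Bockstein map of the deformation $\widetilde V$, followed by a perfect duality \cite{Ben}. If the height of $\zeta_0$ were zero, then $\zeta_0$ would lift to a class in $H^1(G_{\Q,Np},\widetilde V)$ with trivial image in $H^1(\Rob(\delta^{-1}\langle\chi\rangle^s))$. Every lift of $\zeta_0$ is a unit multiple of the image of $\zeta$. The $T_0$-coinvariants of $\Rob(\delta^{-1}\langle\chi\rangle^s)^{\psi=1}$ inject into this $H^1$, so we would get $\Log(\loc_p\zeta)\equiv0\pmod{s^2}$. By (K3), this contradicts $\ord_{s=k/2}L_p(f_k,s)=1$.
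\end{proof}

Together with \eqref{eq:generic} and Theorem~\ref{thm:order}, this proves Theorem~\ref{thm:B}.

\section{Examples}\label{sec:examples}
The only hypothesis to check is that the slope is positive.

Take $N=1$ and $p=7$. The seventh Fourier coefficient of $\Delta$ is $-16744=-7\cdot2392$, so there is a Coleman family of slope $1$ through $\Delta$. Here $Z$ consists of multiples of $6$, and the root number is $(-1)^{k/2}$. For all but finitely many $k\in Z$ with $k\equiv6\pmod{12}$, the function $L_7(f_k,s)$ has a simple zero at the centre. For these weights, the Selmer group is a line on which the $7$-adic height does not vanish.

Now take $p=3$ and the elliptic curve $y^2+y=x^3-7x+6$, which has conductor $5077$, rank $3$ and root number $-1$. It has $7$ points over $\F_3$, so $a_3=-3$ and each of its $3$-stabilizations lies in a Coleman family of slope $1/2$. By \cite[Theorem~18.4]{Kat}, the $3$-adic $L$-function of the curve vanishes to order at least $3$ at the centre. The weight two member therefore gives no starting point for a propagation argument. Nevertheless, for all but finitely many $k\in Z$, the order of vanishing and the Selmer rank both equal $1$ if $k\equiv2\pmod4$, and both equal $0$ if $k\equiv0\pmod 4$.

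\end{document}
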